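\documentclass[12pt,a4paper]{article}
\usepackage{latexsym,amsmath,amssymb,amscd}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\Hb}{\overline{\mathcal{H}}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{Mirror symmetry for the smooth dual\\ of a reductive $p$-adic group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive $p$-adic group. We compactify the category of
depth-zero representations of $G$ to a smooth noncommutative projective variety.
Its derived category is equivalent to a category of equivariant coefficient systems
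on the building of $G$, defined by a condition on singular supports. Under this
equivalence, restriction to the smooth dual is the assembly functor.
Every Bernstein block of $GL(n)$ acquires a compactification with an explicit full
strong exceptional collection.
\end{abstract}

\begin{center}
\bf Introduction
\end{center}

Let $F$ be a nonarchimedean local field with uniformizer $\varpi$ and residue field
$\mathbb{F}_q$, and let $G$ be a connected reductive group over $F$, with Hecke algebra
$\cH(G)$. Two very different spaces are attached to $G$. One is the extended
Bruhat--Tits building $X$. The other is the smooth dual, which lies over the Bernstein
variety. For $GL(n)$, Brodzki and Plymen \cite{BP} showed that the smooth dual is a
disjoint union of varieties $\prod_j Sym^{n_j}\C^\times$ whose cohomology is the periodic
cyclic homology of $\cH(G)$. They proposed its retraction onto the tempered dual as a
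geometric form of the Baum--Connes assembly map.

The Baum--Connes isomorphism \cite{BHP}\cite{La} and its cyclic analogue \cite{HN}
compare the two spaces at the level of abelian groups. When $G$ is a split torus, the
comparison lifts to categories. This is the coherent-constructible correspondence, a form
of mirror symmetry \cite{Bo}\cite{FLTZ1}\cite{Ku}: coherent sheaves on a toric
compactification of a complex torus are constructible sheaves on a real torus.
We prove such a correspondence for all reductive groups.

Let $\Rep_0(G)$ be the category of finitely generated smooth complex representations of
depth zero, and let $\Omega_0$ be the corresponding part of the Bernstein variety.
The compactification depends on a \emph{toric datum}, which consists of a
Weyl-invariant polytope and some lattices. Every $G$ has one.

\begin{theorem}
A toric datum determines a projective variety $\Ob$, in which $\Omega_0$ is open and dense,
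and a coherent sheaf of algebras $\Hb$ on $\Ob$. The coherent $\Hb$-modules over $\Omega_0$
form the category $\Rep_0(G)$.
\end{theorem}
The proof rests on a Paley--Wiener theorem with exact control of supports.

An equivariant coefficient system of depth zero on $X$ has cuspidal constant terms, which
give constructible sheaves on real tori. Let $D_\LL(X)$ be the derived category of those
systems whose constant terms have singular support in the toric skeleta.
\begin{theorem}
There is an equivalence $D_\LL(X)\simeq D^b\Coh(\Ob,\Hb)$. This category is smooth and
proper. Restriction to $\Omega_0$ corresponds to taking the chain complex of the building.
\end{theorem}
On Grothendieck groups, taking chains is compact induction from the stabilizers of cells.
In this sense assembly is restriction from the compactification to the smooth dual.

\begin{theorem}
Every Bernstein block of $GL(n)$ has such a compactification over a product of projective
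spaces, with a full strong exceptional collection. The length of the collection is the
total Betti number of the projective closure $\bigsqcup\prod_j\mathbb{P}^{n_j}$ of the
smooth dual of the block.
\end{theorem}
The endomorphism algebra of the collection is, up to Morita equivalence, an explicit
finite-dimensional convolution algebra. For $n=1$ we recover Beilinson's description
\cite{Be} of $\mathbb{P}^1$.

The idea of compactifying the category of smooth representations is due to Bezrukavnikov
and Kazhdan \cite{BK}. The analogy with toric mirror symmetry is due to Vaintrob
\cite{Va}. For split semisimple groups he constructed a functor from their category to
sheaves on the building, and applied it to $K$-theory. Earlier passages from
representations to the building are in \cite{SS} and \cite{Bez}. To our knowledge, no
equivalence of the kind given in Theorem 2 was known for nonabelian $G$. We use the toric
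theorem of \cite{FLTZ1}\cite{FLTZ2}\cite{Ku} as an input. The main new point is that chains
on a ball commute with cuspidal constant terms (Lemma 1).

Theorems 1 and 2 hold in every residue characteristic, but in depth zero. They reach all
blocks of $GL(n)$ through \cite{BuK}. They reach all blocks of a tamely ramified group,
when $p$ does not divide the order of the absolute Weyl group, through the equivalences with
depth-zero blocks in \cite{AFMO}. In both cases the building used is that of an auxiliary
group. The other blocks of positive depth are not treated.

\mbox{}

\noindent{\bf 1. The Projective Variety $\Ob$}

For $x\in X$ let $G_x$ be the stabilizer, $G_x^0$ the parahoric subgroup, $U_x$ its
pro-$p$ radical, and $\bar G_x=G^0_x/U_x$. Let $e_x\in\cH(G)$ be the idempotent of $U_x$.

A \emph{flat} $L$ is the affine span of a facet in an apartment. Let $\fa_L$ be its vector
space. Let $M=M_L$ be the Levi subgroup whose roots are those constant on $L$, and let
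$X_M\subset X$ be its building. Then $L$ is a minimal facet of $X_M$. The groups
\[
K_L=M\cap G_x^0,\qquad K_L^+=M\cap U_x,\qquad \bar M_L=K_L/K_L^+
\]
do not depend on $x\in L$. The elements $\lambda(\varpi)$, with $\lambda$ a cocharacter of
the split centre of $M$, form a group $\Pi_M$. It acts on $L$ as a lattice of translations,
with which we identify it.

We write $(L,N)$ for a flat together with the unipotent radical $N$ of a parabolic subgroup
with Levi factor $M_L$. There are finitely many $G$-orbits of such pairs.
Put $N_x=N\cap G_x$. We use the following standard facts; see \cite{KP} for the first three.

\begin{itemize}
\item[(B1)] Each $N$-orbit in $X$ meets $X_M$ exactly once. This defines a retraction
$r:X\to X_M$.
\item[(B2)] Let $y,z$ lie in an apartment. Then $G_y^0\cap G_z=G_y\cap G_z^0$. Its image in
$\bar G_z$ is the parabolic subgroup given by the affine roots with
$\psi(z)=0\le\psi(y)$, and the image of $U_y\cap G_z$ is its unipotent radical.
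\item[(B3)] If $y$ lies in the apartment $\mathbb{A}$, then
$G_y^0\backslash X=W_y\backslash\mathbb{A}$, where $W_y$ is the Weyl group of $\bar G_y$.
\item[(HL)] Let two parabolic subgroups of a finite reductive group have a common Levi
factor and unipotent radicals $U,U'$. In any complex representation, averaging over $U'$ is
a bijection from the $U$-fixed vectors to the $U'$-fixed vectors \cite{HL}.
\end{itemize}

Fix $(L,N)$. If $x\in L$ and $E$ is a $\bar G_x$-module, let $c(E)$ be the cuspidal part of
the $\bar M_L$-module $E_{N_x}$. These functors are exact. By Harish-Chandra theory they are
\emph{jointly faithful} as $(L,N)$ runs over the pairs with $x\in L$. In particular, they
detect inclusions between submodules. If $\pi$ is a smooth representation of $G$, let $c\pi$
be the cuspidal part of the $\bar M_L$-module $(\pi_N)^{K_L^+}$.

A \emph{based module} is a smooth representation $E=\bigoplus_{z\in X}E_z$ of $G$ such that
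$gE_z=E_{gz}$ and $U_z$ acts trivially on $E_z$. For $B\subset X$ put
$E[B]=\bigoplus_{z\in B}E_z$. Part (a) of the next lemma is known \cite{MP}\cite{Mo}.

\begin{lemma}
Let $x\in L$.
\begin{itemize}
\item[\rm(a)] For every smooth representation $\pi$, the natural map $c(e_x\pi)\to c\pi$ is
bijective.
\item[\rm(b)] If $E$ is based, then $cE=\bigoplus_{z\in L}c(E_z)$.
\item[\rm(c)] If moreover $B\subset X$ is bounded and $G_x$-stable, and $r(B)\subset B$,
then the map in {\rm(a)} identifies $c(e_xE[B])$ with $\bigoplus_{z\in L\cap B}c(E_z)$.
\end{itemize}
\end{lemma}
Proof. (a) Choose $v\in\fa_L$ such that $N_{x+sv}$ increases to $N$ as $s\to\infty$. Put
$J_s=U_{x+sv}$. This group is the product of $J_s\cap N$, of $K_L^+$, and of a subgroup of
the opposite radical which decreases to $1$. For small $s>0$ it equals $J=N_xU_x$.

The group $J_s$ is locally constant in $s$ outside a discrete set. At a point $s_0$ of that
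set, the groups on the two sides map to opposite unipotent radicals in $\bar G_{x+s_0v}$.
By (HL), averaging over $J_s\cap N$ is therefore a bijection $\pi^J\to\pi^{J_s}$ for all
$s>0$ outside the discrete set. It does not change the image in $\pi_N$. A vector with image
$0$ is killed by this averaging when $s$ is large, and each vector of $(\pi_N)^{K_L^+}$ comes
from $\pi^{J_s}$ when $s$ is large. So $\pi^J\to(\pi_N)^{K_L^+}$ is bijective. Take
cuspidal parts.

(b) By (B1), $E_N=\bigoplus_{z\in X_M}(E_z)_{N_z}$. Let $z\in X_M\setminus L$. The
contribution of the orbit $K_Lz$ to $(E_N)^{K_L^+}$ is induced from the image of
$K_L\cap G_z$ in $\bar M_L$. By (B2) for $M$, this is a parabolic subgroup whose unipotent
radical is the image of $K_L\cap U_z$, and so acts trivially. The parabolic subgroup is
proper, because $L$ is a minimal facet of $X_M$. Hence the contribution has no cuspidal part.

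(c) We may assume that $E$ is supported on one orbit, with each $E_z$ finite-dimensional.
Since $r(B)\subset B$, the proof of (a) gives an injection
\begin{equation}\label{inj}
E[B]^J\longrightarrow\Big(\bigoplus_{z\in B\cap X_M}(E_z)_{N_z}\Big)^{K_L^+}.
\end{equation}
We show that the two sides have the same finite dimension.

Put $x'=x+sv$ with $s>0$ small, so that $J=U_{x'}$ and $\bar G_{x'}=\bar M_L$. By (B3),
$G^0_{x'}\backslash X=K_L\backslash X_M$. By (B2), for $z\in X_M$ the groups
$G^0_{x'}\cap G_z$ and $K_L\cap G_z$ have the same image in $\bar M_L$. Hence
$J\backslash X=K_L^+\backslash X_M$.

The orbit of $z\in B\cap X_M$ contributes to the left side of (\ref{inj}) the vectors of
$E_z$ fixed by $J\cap G_z$. It contributes to the right side those fixed by
$N_z(K_L^+\cap G_z)$. Work in an apartment of $X_M$ containing $x$ and $z$. The images of
these two groups in $\bar G_z$ are the unipotent radicals defined by the vectors $(x-z)+sv$
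and $v+s(x-z)$, for small $s>0$. The two parabolic subgroups have a common Levi factor,
given by the roots which vanish on both $v$ and $x-z$. By (HL) the contributions have equal
dimension. So (\ref{inj}) is bijective. Take cuspidal parts and use (b).
\qed

Let $\fa$ be the vector space of an apartment and $W$ the finite Weyl group. Let
$Q=-Q\subset\fa$ be a $W$-invariant convex polytope with nonempty interior. It is the unit
ball of a norm. Measuring in apartments, we obtain a $G$-invariant metric $d$ on $X$, with
closed balls $B(x,t)$. The retractions $r$ do not increase $d$, since on any segment they are
piecewise given by elements of $G$. Put $Q_L=Q\cap\fa_L$. Then $B(x,t)\cap L=x+tQ_L$ for
$x\in L$.

A \emph{toric datum} consists of such a polytope $Q$ and, for each flat $L$, a coset
$L_\Z\subset L$ of a lattice $\Lambda_L\subset\fa_L$. We require that $(gL)_\Z=gL_\Z$, that
$Q_L$ has its vertices in $\Lambda_L$, and that the normal fan $\Sigma_L$ of $Q_L$ is
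smooth for the dual lattice.

Toric data exist. Let $\Lambda$ be $1/m$ times the sum of a rational lattice in $\fa^W$ and
the coroot lattice of the system of reduced roots. Fix a special point $o$ of the apartment,
and take $m$ so divisible that $o+\Lambda$ is preserved by the stabilizer of the apartment.
Let $Q$ be the product of a symmetric lattice cube and the convex hull of
$W\cdot2\rho^\vee$. For a flat $L$ in the apartment, let $L_\Z$ be the projection of
$o+\Lambda$ to $L$ along the coroots of $M$. Averaging over the Weyl group of $M$ shows that
$Q_L$ is the projection of $Q$. So $\Sigma_L$ consists of the cones of the normal fan of $Q$
which annihilate the coroots of $M$. Each of these is spanned by part of a basis of
$\Lambda^*$. Extend to all flats by $G$.

Fix a toric datum. The union $Y$ of the sets $L_\Z$ has finitely many $G$-orbits; let $Y_0$
be a set of representatives. For $x\in Y$, let $\varepsilon_x\in\C[\bar G_x]\subset\cH(G)$
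be the sum of the central idempotents of those irreducible representations $\rho$ which have
$c(\rho)\neq0$ for some $(L,N)$ with $x\in L_\Z$. The cuspidal support of $\rho$ determines
the flat $L\ni x$ up to $G^0_x$. Hence, for every $(L,N)$ with $x\in L$ and every
$\bar G_x$-module $E$,
\begin{equation}\label{eps}
c(\varepsilon_xE)=c(E)\ \mbox{ if }x\in L_\Z,\qquad c(\varepsilon_xE)=0\ \mbox{ otherwise}.
\end{equation}

By (\ref{eps}) and Lemma 1(a), no irreducible representation of depth zero is killed by all
the $\varepsilon_x$. The representations of depth zero form a direct factor of the smooth
category \cite{MP}. So $\Rep_0(G)$ is the category of finitely generated modules over
\[
A=\bigoplus_{x,y\in Y_0}\varepsilon_x\cH(G)\varepsilon_y ,
\]
and the centre $Z(A)$ is the ring of regular functions on $\Omega_0$ \cite{BD}.

Let $A_t$ consist of the elements whose $(x,y)$ entry is supported on
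$\{g: d(x,gy)\le t\}$. Then $A_sA_t\subset A_{s+t}$, and we form the Rees algebra
\[
R=\bigoplus_{t\ge0}A_tT^t\subset A[T].
\]

\setcounter{theorem}{0}
\begin{theorem}
The centre $Z(R)$ is a finitely generated algebra, and $R$ is a finite $Z(R)$-module.
The projective variety $\Ob=\mathrm{Proj}\,Z(R)$ contains $\Omega_0$ as the dense open set
$T\ne0$, and distinct components of $\Omega_0$ have disjoint closures.

The category of finitely generated graded $R$-modules modulo finite-dimensional ones is the
category $\Coh(\Ob,\Hb)$ of coherent modules over a coherent sheaf of algebras. Its quotient
by the modules supported on $T=0$ is $\Rep_0(G)$.
\end{theorem}
Proof. The module $\cH(G)\varepsilon_y$ is based: its part of degree $z$ consists of the
functions supported on $\{g:gy=z\}$. Let $E$ be the sum of these modules over $y\in Y_0$.
The algebra $A$ acts on $E$ from the right. So it acts on each
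$cE=\bigoplus_{z\in L_\Z}c(E_z)$, and the actions are jointly faithful. We claim that
\begin{equation}\label{PW}
a\in A_t\iff
\begin{array}{l}
\mbox{for every $(L,N)$, the operator $a$ on $cE$}\\
\mbox{moves degrees by a distance at most $t$.}
\end{array}
\end{equation}
Indeed, $a\in A_t$ means that $E_za\subset e_zE[B(z,t)]$ for all $z\in Y$. This is an
inclusion of $\bar G_z$-submodules of $e_zE$, so it can be tested with the functors $c$.
Now apply Lemma 1(c).

For a Levi subgroup $M=M_L$, the algebra $S_M=\bigoplus_t\C[\Pi_M\cap tQ_L]T^t$ is finitely
generated. The module $cE$ is free of finite rank over $\C[\Pi_M]$, with a homogeneous basis.
By (\ref{PW}), the matrix entries of $R$ in this basis lie in $T^{-k}S_M$ for some fixed $k$.
Thus $R$ embeds in a finite module over
\[
S=\prod_M S_M^{W(M)},\qquad W(M)=N_G(M)/M,
\]
where $M$ runs over the conjugacy classes of Levi subgroups.

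An invariant $f\in\C[\Pi_M]^{W(M)}$ defines a regular function $z_f$ on $\Omega_0$. At a
cuspidal pair with Levi subgroup $M$, evaluate $f$ on the central character; on the other
components put $z_f=0$. Now $cE$ lies in the supercuspidal part of the $M_L$-module $E_N$
\cite{MP}\cite{Mo}. Let $\Pi_M$ act through the normalized Jacquet module. Then $z_f$ acts
on $cE$ by $f$ if $M_L=M$, and by $0$ if $M_L$ is not conjugate to $M$ \cite{BD}. By
(\ref{PW}), $fT^t\mapsto z_fT^t$ maps $S$ into $Z(R)$, and the embedding above is $S$-linear.
Since $S$ is finitely generated, the finiteness assertions follow. Moreover $Z(R)$ is reduced,
$T$ is not a zero divisor, and $Z(R)[T^{-1}]=Z(A)[T^{\pm1}]$. So $\Omega_0$ is open and dense.

The projection $X_M\to L$ grades $E_N$ by $L$. Multiplication by a character of the degree
intertwines $E_N$ with an unramified twist of itself. An idempotent of $Z(A)$ acts on $E_N$
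as a sum of Bernstein projectors of $M$, and these are unchanged by unramified twists. So it
preserves the grading, and lies in $A_0$ by (\ref{PW}). This separates the closures of the
components.

Choose $m$ such that the $m$th Veronese subring of $Z(R)$ is generated in degree one. For
$f\in Z(R)_m$, graded $R_f$-modules are the same as modules over the matrix algebra
$((R_f)_{i-j})_{0\le i,j<m}$. These algebras glue to the required sheaf $\Hb$. Restriction to
$\Omega_0$ sends a graded module $\bigoplus_t\mathcal{M}_t$ to the $A$-module
$\varinjlim_T\mathcal{M}_t$.
\qed

\mbox{}

\noindent{\bf 2. A constructible model for the Hecke algebra $\cH(G)$}

Choose a $G$-invariant affine triangulation of $X$ which refines the facets and has finitely
many orbits. We require that stabilizers fix simplices pointwise, and that $B(x,t)$ is a
subcomplex for all $x\in Y$ and all integers $t\ge0$. To construct one, cut an apartment
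$\mathbb{A}$ by the walls and by the hyperplanes which define the polytopes $x+tQ$, for
$x\in Y\cap\mathbb{A}$. This arrangement is locally finite since $Q$ is rational. Subdivide
barycentrically and extend by $G$.

A \emph{coefficient system} $V$ consists of finite-dimensional spaces $V_\sigma$ and
compatible maps $V_\tau\to V_\sigma$ for faces $\sigma\le\tau$. Let $\cC$ be the category of
$G$-equivariant coefficient systems in which $U_\sigma$ acts trivially on $V_\sigma$. For
an irreducible representation $\rho$ of $G_\sigma/U_\sigma$, the functor
$V\mapsto\Hom_{G_\sigma}(\rho,V_\sigma)$ is corepresented by a projective object
$P_\sigma(\rho)$. So $\cC$ is the category of modules over a finite-dimensional directed
algebra, and the $P_\sigma(\rho)$ form a full exceptional collection in $D^b(\cC)$.

Write $C_*(B;V)$ for the chain complex of a subcomplex $B$. We have
$C_*(X;P_\sigma(\rho))\simeq\mathrm{ind}_{G_\sigma}^G\rho$, and we call $C_*(X;-)$ the
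\emph{assembly functor}.

Let $\cC_L$ be the category of $\Pi_M$-equivariant coefficient systems on $L$. The
\emph{cuspidal constant term} of $V$ along $(L,N)$ is the object $cV$ of $\cC_L$ given by
$(cV)_\sigma=c(V_\sigma)$. These functors are exact and jointly faithful. The chain groups
of $V$ are based modules, graded by barycentres. So Lemma 1 gives
\begin{equation}\label{chains}
cC_*(X;V)=C_*(L;cV),\qquad c\big(e_xC_*(B;V)\big)=C_*(B\cap L;cV)
\end{equation}
for $x\in L$ and for subcomplexes $B$ as in Lemma 1(c). This holds also when the $V_\sigma$
are infinite-dimensional.

Linear duality identifies $D^b(\cC_L)^{op}$ with the category of complexes of sheaves on the
torus $L/\Pi_M$ which are constructible for the triangulation. Let $D_L\subset D^b(\cC_L)$
consist of the objects whose duals have singular support in the \emph{skeleton}
\[
\LL_L=\bigcup_{\gamma\in\Sigma_L}(L_\Z+\gamma^\perp)\times\gamma\ \subset\ T^*L .
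\]
No sign convention is involved, since $Q=-Q$. Define
\[
D_\LL(X)=\{V\in D^b(\cC): cV\in D_L\mbox{ for all }(L,N)\}.
\]

For a finite subcomplex $Z\subset L$, let $\theta(Z)$ be the complex of coefficient systems on
$L$ whose value at $\sigma$ is the complex of cochains of $Z$ supported on the simplices
$\tau\ge\sigma$. It corepresents $C_*(Z;-)$, and its linear dual is the dualizing complex of
$Z$. Let $\tilde\theta(Z)\in D^b(\cC_L)$ be the sum of its $\Pi_M$-translates.

We recall the toric theorem \cite{FLTZ1}\cite{FLTZ2}\cite[Theorem 1.2]{Ku}. Let
$\mathcal{X}_L$ be the quotient stack of the smooth projective toric variety of
$(Q_L,\Lambda_L)$ by the finite group $\Hom(\Lambda_L/\Pi_M,\C^\times)$. Then
$D^b\Coh\,\mathcal{X}_L$ is equivalent to the category of constructible complexes on
$L/\Pi_M$ with singular support in $\LL_L$. For $t\ge1$, the twists of $\mathcal{O}(t)$ by
characters correspond to the duals of the objects $\tilde\theta(z+tQ_L)$, $z\in L_\Z$.
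We need two consequences.
\begin{itemize}
\item[(T1)] For each $k$, the objects $\tilde\theta(z+tQ_L)$ with $z\in L_\Z$ and $t\ge k$
generate $D_L$ as a thick subcategory.
\item[(T2)] $D_L$ is saturated, hence admissible in $D^b(\cC_L)$ \cite{BoK}.
\end{itemize}

We now lift the objects $\theta(Z)$ to the building. Let $y$ be a vertex, and let
$\varepsilon$ be $e_y$ or (if $y\in Y$) $\varepsilon_y$. A \emph{family} $B$ over $y$ consists
of finite subcomplexes $B_z\ni z$, for $z\in Gy$, such that $B_{gz}=gB_z$ and, for every
$(L,N)$,
\[
r(B_z)\subset B_{r(z)}\ \mbox{ for all $z$},\qquad B_z\cap L\mbox{ is convex when }z\in L .
\]
Balls of a fixed integer radius around an orbit in $Y$ form a family. Regard the based module
$E=\cH(G)\varepsilon$ as an object of $\cC$ supported on $Gy$. It corepresents
$V\mapsto\varepsilon V_y$.

\begin{lemma}
The functor $V\mapsto\varepsilon C_*(B_y;V)$ is corepresented by a bounded complex $\Theta_B$
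of projective objects of $\cC$. For every $(L,N)$,
\[
c\Theta_B\cong\bigoplus_{z\in L\cap Gy}c(E_z)\otimes\theta(B_z\cap L),
\]
where $\Pi_M$ permutes the summands. The map $\Theta_B\to E$ induced by $y\in B_y$ becomes the
sum of the maps $\theta(B_z\cap L)\to\theta(\{z\})$.
\end{lemma}
Proof. For $V\in\cC$ define a complex $\mathbb{D}V$ of projective objects by
\[
(\mathbb{D}V)^i_\sigma=\bigoplus_{\tau\ge\sigma,\ \dim\tau=i}V_\tau^*\ \subset\ C^i_c(X;V^*).
\]
Then $\Hom(\mathbb{D}V,V')$ is the complex of $G$-invariant locally finite chains with
coefficients in $V\otimes V'$. Define $\mathbb{D}$ on $\cC_L$ by the same formula.

We check that $c\mathbb{D}V\cong\mathbb{D}cV$. Let $\sigma\subset L$. By (B1), each
$N_\sigma$-orbit of simplices $\tau\ge\sigma$ contains exactly one simplex of $X_M$. So
$(c\mathbb{D}V)_\sigma$ is the part of $cC^*_c(X;V^*)$ with $\tau\ge\sigma$. Integration over
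$N$ identifies the complex $C_c^*(X;V^*)_N$ with the complex of finitely supported linear
forms on $C_*(X;V)_N$. This identification preserves the grading by simplices and commutes
with $K_L$. By Lemma 1(b) it gives $cC^*_c(X;V^*)=C_c^*(L;(cV)^*)$, as required. The action of
$\Pi_M$ is respected up to a modulus character.

Put $B^\sigma=\{z\in Gy:\sigma\subset B_z\}$ and $V^B_\sigma=e_\sigma E[B^\sigma]$, with the
inclusions as transition maps. Let $\Theta_B=\mathbb{D}V^B$. Since $U_\tau$ acts trivially on
$V'_\tau$, the factor $e_\tau$ may be dropped when we take invariant chains. Hence
\[
\Hom(\Theta_B,V')=\big(E_y\otimes C_*(B_y;V')\big)^{G_y}=\varepsilon C_*(B_y;V'),
\]
because $E_y=\C[G_y/U_y]\varepsilon$ is self-dual.

For $\sigma\subset L$, the set $B^\sigma$ is finite and stable under $G_\sigma$ and $r$. By
Lemma 1(c), applied at the barycentre of $\sigma$, we have
$(cV^B)_\sigma=\bigoplus_{z\in L\cap B^\sigma}c(E_z)$ as a subspace of $cE$. So $cV^B$ is the
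sum of the constant systems $c(E_z)$ on the sets $B_z\cap L$. Apply $\mathbb{D}$ and use the
self-duality of $E_z$. All these identifications are natural for inclusions of families,
which gives the last assertion.
\qed

\begin{lemma}
Let $B$ be a family over $y$, and let $x$ be a vertex. Let $B'$ be a finite subcomplex and
$B''$ a bounded set, both $G_x$-stable. Suppose that, for every $(L,N)$ with $x\in L$,
\begin{itemize}
\item[\rm(i)] $r$ maps $B'$ and $B''$ into themselves, and $B'\cap L$ is convex;
\item[\rm(ii)] for $z\in L\cap Gy$, the set $(B_z\setminus B')\cap L$ is empty if $z\in B''$
and contractible otherwise.
\end{itemize}
Then $e_xC_*(B';\Theta_B)$ has homology only in degree $0$, and $\Theta_B\to E$ maps this
homology isomorphically onto $e_xE[B'']$.
\end{lemma}
Proof. Put $Z=B_z\cap L$ and $Z'=B'\cap L$. The complex $C_*(Z';\theta(Z))$ is built from the
complexes $C_*(\bar\tau\cap Z')$, for $\tau\subset Z$. Each set $\bar\tau\cap Z'$ is convex or
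empty. So the complex is quasi-isomorphic to $C^*(Z,Z_0)$, where $Z_0$ consists of the closed
simplices which miss $Z'$. The subcomplex $Z\cap Z'$ is convex, hence full, so $Z_0$ is a
deformation retract of $Z\setminus Z'$.

By (ii), $C_*(Z';\theta(Z))$ is acyclic if $z\notin B''$. If $z\in B''$, it maps
quasi-isomorphically to $C_*(Z';\theta(\{z\}))=\C$. By (\ref{chains}), Lemma 2 and Lemma 1(c),
the assertion holds after applying each functor $c$. These functors are exact and jointly
faithful on $\bar G_x$-modules.
\qed

For $x\in Y$ and $t\ge0$, let $\Theta_{x,t}$ corepresent $\varepsilon_xC_*(B(x,t);-)$. By
Lemma 2 and (\ref{eps}), it belongs to $D_\LL(X)$.

\begin{lemma}
For each $k$, the objects $\Theta_{x,t}$ with $t\ge k$ generate $D_\LL(X)$ as a thick
subcategory. The category $D_\LL(X)$ is a semiorthogonal component of $D^b(\cC)$.
\end{lemma}
Proof. By (T2), $D_L$ is the right orthogonal of an object $\Xi_L$ which, together with $D_L$,
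generates $D^b(\cC_L)$. The functors $V\mapsto c(V_\sigma)$ are corepresented by projective
objects of $\cC$. Hence $V\mapsto R\Hom(\Xi_L,cV)$ is corepresented by a bounded complex of
projectives $\Xi_{L,N}$. Let $\mathcal{K}$ be the thick subcategory generated by these
complexes, so that $D_\LL(X)=\mathcal{K}^\perp$. Let $\mathcal{T}\subset\mathcal{K}^\perp$ be
the thick subcategory generated by the $\Theta_{x,t}$ with $t\ge k$.

Let $V$ be a complex, possibly unbounded and with infinite-dimensional values, which is right
orthogonal to $\mathcal{K}$ and $\mathcal{T}$. By (\ref{eps}) and (\ref{chains}), each $cV$ is
right orthogonal to $\Xi_L$ and to the objects in (T1). So each $cV$ is acyclic, and so is $V$.
A set of compact objects with zero right orthogonal generates all compact objects \cite{Ne}.
Thus $\mathcal{K}$ and $\mathcal{T}$ generate $D^b(\cC)$.

We have $\Hom(\mathcal{K},\mathcal{T})=0$, and both categories are idempotent complete. Hence
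the objects $V$ which fit into a triangle $V'\to V\to V''$, with $V'\in\mathcal{K}$ and
$V''\in\mathcal{T}$, form a thick subcategory. So every object fits into such a triangle, and
$\mathcal{T}=\mathcal{K}^\perp$.
\qed

By the triangle inequality, the action of $\cH(G)$ on $C_*(X;V)$ makes
\[
\Gamma(V)=\bigoplus_{t\ge0}\ \bigoplus_{x\in Y_0}\varepsilon_xC_*(B(x,t);V)\,T^t
\]
a complex of graded $R$-modules. The functor $\Gamma$ is exact.

\begin{theorem}
The functor $\Gamma$ is an equivalence in the commutative diagram
\[
\begin{CD}
D_\LL(X) @>{\Gamma}>> D^b\Coh(\Ob,\Hb)\\
@V{C_*(X;-)}VV @VV{\mathrm{restriction}}V\\
D^b\Rep_0(G) @= D^b\Coh(\Omega_0,\Hb)
\end{CD}
\]
in which the vertical functors are Verdier quotients. The category $D^b\Coh(\Ob,\Hb)$ is
smooth and proper. Its Grothendieck group $K_0$ is free of finite rank, and its Hochschild
homology is $K_0\otimes\C$, placed in degree $0$.
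\end{theorem}
Proof. We first apply Lemma 3 to balls. Let $Z=z+sQ_L$ and $Z'=x+tQ_L$, with $s\le t$. Then
$Z\subset Z'$ if and only if $d(x,z)\le t-s$. Otherwise $Z\setminus Z'$ is contractible. This
is clear if $s=0$. If $0<s<t$, then $Z'$ is the image of $Z$ under a dilation whose centre lies
outside $Z$. A ray from the centre which meets $Z$ meets $Z\setminus Z'$ in a nonempty interval
starting at its point of entry into $Z$. So $Z\setminus Z'$ retracts onto the set of entry
points, which is homeomorphic to a convex set. If $s=t$, use lines parallel to $x-z$ in place
of rays.

Take $B'=B(x,t)$ and $B''=B(x,t-s)$ in Lemma 3. It shows that, in degrees $t\ge s$, the map
\[
\Gamma(\Theta_{y,s})\longrightarrow\Gamma(\Theta_{y,0})=R\varepsilon_y\qquad(y\in Y_0)
\]
identifies the homology of $\Gamma(\Theta_{y,s})$ with $T^sR\varepsilon_y$. The remaining
degrees are finite-dimensional. By Lemma 4, $\Gamma(V)$ has finitely generated homology for
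every $V\in D_\LL(X)$. So the upper functor is defined.

The identity of $\Theta_{x,t}$ is a homology class of degree $t$ in $\Gamma(\Theta_{x,t})$.
Its image in $R\varepsilon_x$ is $T^t\varepsilon_x$. It therefore defines a morphism
$R\varepsilon_x(-t)\to\Gamma(\Theta_{x,t})$ which is invertible in $D^b\Coh(\Ob,\Hb)$. By the
Yoneda lemma, the map which $\Gamma$ induces on $\Hom(\Theta_{x,t},V[i])$ is then the canonical
map
\[
\varepsilon_xH^i(\Gamma V)_t\longrightarrow
\Hom_{D^b\Coh(\Ob,\Hb)}\big(R\varepsilon_x(-t),\Gamma V[i]\big).
\]
Fix $V\in D_\LL(X)$. By Theorem 1 and Serre's theorem, there is a $k$ such that this map is
bijective for all $i$ and all $t\ge k$. By Lemma 4 these $\Theta_{x,t}$ generate $D_\LL(X)$.
So $\Gamma$ is fully faithful.

By Lemma 4, $D_\LL(X)$ is a semiorthogonal component of the derived category of a directed
algebra. Hence it is smooth, proper and saturated. Let $\mathcal{F}\in D^b\Coh(\Ob,\Hb)$. The
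functor $\Hom(\Gamma(-),\mathcal{F})$ is of finite type, because coherent sheaves on $\Ob$ have
finite-dimensional cohomology. So it is represented by some $V$. The cone of
$\Gamma V\to\mathcal{F}$ is right orthogonal to $R(-t)$ for all $t\ge0$, hence is zero. Thus
$\Gamma$ is an equivalence.

The diagram commutes because the balls exhaust $X$. The right vertical functor is derived
from a Serre quotient, so it is a Verdier quotient. Finally, $K_0$, Hochschild homology and the
Chern character are additive in semiorthogonal decompositions. So the last assertion is
inherited from $D^b(\cC)$.
\qed

We can now locate the points of the smooth dual. Let $\pi\in\Rep_0(G)$ have finite length,
and let $V_\pi=(e_\sigma\pi)$ be its Schneider--Stuhler system \cite{SS}. By Lemma 1(a),
$cV_\pi$ is the local system on $L/\Pi_M$ whose monodromy is the action of $\Pi_M$ on $c\pi$.
So $V_\pi\in D_\LL(X)$. By (\ref{chains}), the augmentation $e_xC_*(B(x,t);V_\pi)\to e_x\pi$
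is a quasi-isomorphism. Hence $\Gamma(V_\pi)$ is $\pi$ itself, regarded as a skyscraper module
on $\Ob$. Points are mirror to local systems, with the Jacquet exponents as monodromy.

The condition on singular supports only records the choice of compactification. Let $V$ be
any equivariant system of depth zero on a rational triangulation. Choose $\Lambda$ so that
$o+\Lambda$ contains the vertices in the apartment. By \cite{CHS}, choose a smooth projective
fan in $\fa^*$, invariant under $W$ and $-1$, in which the annihilators of the simplices and of
the coroots are unions of cones. Take an invariant lattice polytope $Q$ with this normal fan,
and define $L_\Z$ by projection as before. Then $\LL_L$ contains the conormal bundle of every
simplex of $L$. So, after subdivision, $V\in D_\LL(X)$.

\mbox{}

\noindent{\bf 3. An exceptional collection for $GL(n)$}

Let $G=GL(n)$. Then $X$ is the space of additive norms on $F^n$. A basis $(b_i)$ gives an
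apartment $\mathbb{R}^n$, in which $x$ is the norm
$\sum a_ib_i\mapsto\min_i(\mathrm{val}\,a_i+x_i)$. Take $Q=[-1,1]^n$, and let $L_\Z$ be the
set of integer-valued norms in $L$. One coordinate from each of the $m$ blocks of $M_L$
identifies $(L,L_\Z,Q_L)$ with $(\mathbb{R}^m,\Z^m,[-1,1]^m)$. So this is a toric datum, and
$\LL_L$ is the union of the conormal bundles of the faces of the unit cubical tiling.

Let $\mathfrak{o}$ be the ring of integers of $F$. The algebra $A$ is the Hecke algebra of the
subgroup $1+\varpi M_n(\mathfrak{o})$. The subspace $A_t$ is given by the support condition
$g,g^{-1}\in\varpi^{-t}M_n(\mathfrak{o})$.

The norms with values in $\frac12\Z$ form $n+1$ orbits. They are represented by the points
$z_k=(\frac12,\ldots,\frac12,0,\ldots,0)$ with $k$ entries $\frac12$, and
\[
G_{z_k}/U_{z_k}=GL(k,\mathbb{F}_q)\times GL(n-k,\mathbb{F}_q).
\]
Norms are ordered pointwise, and rounding the values of a norm gives a norm. Put
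\[
\square_z=\{x\in X:\lfloor z\rfloor\le x\le\lceil z\rceil\}.
\]
If $z$ has values in $\frac12\Z$, then $\square_z$ meets each flat through $z$ in the closed
face of the cubical tiling with centre $z$. Define
\[
\mathcal{B}_n=\bigoplus_{k,l=0}^n\big\{f\in e_{z_k}\cH(G)e_{z_l}:
f(g)=0\mbox{ unless }gz_l\in\square_{z_k}\big\}.
\]
This is a finite-dimensional algebra under convolution.

\begin{theorem}
For $G=GL(n)$ we have
\[
D^b\Coh(\Ob,\Hb)\simeq D^b(\mathcal{B}_n\mbox{\rm-mod}).
\]
This category has a full strong exceptional collection indexed by the irreducible
representations $\rho$ of the groups $GL(k,\mathbb{F}_q)\times GL(n-k,\mathbb{F}_q)$,
$0\le k\le n$. The member indexed by $\rho$ restricts to $\mathrm{ind}_{G_{z_k}}^G\rho$ over
$\Omega_0$.

Let $\Omega=\prod_iSym^{m_i}\C^\times$ be a Bernstein component of any depth. Its block has a
smooth compactification over $\prod_i\mathbb{P}^{m_i}$ with a full strong exceptional
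collection, indexed by a choice of a bipartition of each $m_i$. If
$\bigsqcup\prod_jSym^{n_j}\C^\times$ is the smooth dual of the block, the length of the
collection is $\dim H^*(\bigsqcup\prod_j\mathbb{P}^{n_j};\C)$.
\end{theorem}
Proof. Choose the triangulation to refine the hyperplanes $x_i\in\frac12\Z$. A retraction $r$
replaces a norm by the sum of the induced norms on the graded pieces of a flag. It preserves
order and commutes with rounding. So the sets $\square_z$ form a family over each $z_k$. Let
$\Theta_k$ corepresent $e_{z_k}C_*(\square_{z_k};-)$, and put $E^k=\cH(G)e_{z_k}$. By Lemma 2,
$\Theta_k\in D_\LL(X)$.

If $Z,Z'$ are closed faces of a cubical tiling, then $Z\setminus Z'$ is convex. It is empty
exactly when the centre of $Z$ lies in $Z'$. Lemma 3, with $B'=B''=\square_{z_k}$, gives
\[
\Hom(\Theta_k,\Theta_l)=e_{z_k}E^l[\square_{z_k}],\qquad
\Hom(\Theta_k,\Theta_l[i])=0\quad(i\ne0).
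\]
The map $C_*(X;\Theta_l)\to E^l$ is a quasi-isomorphism. Indeed this holds after applying
each $c$, by (\ref{chains}) and Lemma 2, and these functors are jointly faithful on
$\Rep_0(G)$ by Lemma 1(a). The displayed identification sends a morphism to the image of
$e_{z_k}$ under the induced map $E^k\to E^l$. Hence
$\mathrm{End}(\bigoplus_k\Theta_k)^{op}=\mathcal{B}_n$.

The set $\square_{z_k}$ contains no point of $Gz_l$ for $l>k$, and no point of $Gz_k$ other
than $z_k$. So $\mathcal{B}_n$ is triangular, with the semisimple algebras
$\C[G_{z_k}/U_{z_k}]$ on the diagonal. The indecomposable summands of the $\Theta_k$ therefore
form a strong exceptional collection, with the stated indexing and restrictions.

Let $V\in D_\LL(X)$ be right orthogonal to this collection. By (\ref{chains}), $C_*(Z;cV)$ is
acyclic for each closed face $Z$ of the tiling of each flat. By Mayer--Vietoris the same holds
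for finite unions of faces, in particular for the cubes $x+tQ_L$. So $\Gamma(V)$ is acyclic,
and $V=0$ by Theorem 2. Thus the collection is full, and $\bigoplus_k\Theta_k$ is a tilting
object.

By Theorem 1 the compactified category splits according to Bernstein components. Consider the
Iwahori component $Sym^n\C^\times$. By (\ref{PW}), a symmetric Laurent polynomial on it lies in
$A_t$ exactly when its exponents lie in $[-t,t]^n$. So its closure is
$Sym^n\mathbb{P}^1=\mathbb{P}^n$. The exceptional objects over this closure are those for which
$\rho$ has a vector fixed by a Borel subgroup. They are indexed by the bipartitions of $n$.

By \cite{BuK}, an arbitrary block is equivalent to the Iwahori block of a product
$\prod_iGL(m_i,F_i)$, with $F_i/F$ unramified. The argument above applies to this product with
the product datum.

It remains to count. By \cite{BP}, the factor $Sym^m\C^\times$ contributes to the smooth dual
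one component $\prod_jSym^{n_j}\C^\times$ for each solution of $\sum_jjn_j=m$. The total Betti
number of $\prod_j\mathbb{P}^{n_j}$ is $\prod_j(n_j+1)$. The sum of these numbers is the
coefficient of $u^m$ in $\prod_j(1-u^j)^{-2}$, which is the number of bipartitions of $m$.
\qed

{\sc Example}. Let $G=GL(2)$. The set $\square_{z_0}$ is a point, $\square_{z_1}$ is a segment,
and $\square_{z_2}$ consists of $q+1$ triangles with a common edge. The smooth dual of the
Iwahori block is $Sym^2\,\C^\times\sqcup\C^\times$. Its projective closure
$\mathbb{P}^2\sqcup\mathbb{P}^1$ has total Betti number $5$. The five exceptional objects
correspond to the trivial and Steinberg representations at $z_2$, the trivial character at
$z_1$, and the trivial and Steinberg representations at $z_0$. There is a two-dimensional space
of morphisms from each object at $z_2$ to the object at $z_1$, and from that object to each
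object at $z_0$. From $z_2$ to $z_0$ the dimension is $3$ when the two representations agree,
and $1$ otherwise.

\begin{thebibliography}{99}
\footnotesize
\bibitem{AFMO} J.~D. Adler, J. Fintzen, M. Mishra, K. Ohara, Reduction to depth zero for tame
$p$-adic groups via Hecke algebra isomorphisms, arXiv:2408.07805.
\bibitem{BHP} P. Baum, N. Higson, R.~J. Plymen, A proof of the Baum--Connes conjecture for
$p$-adic $GL(n)$, C. R. Acad. Sci. Paris 325 (1997), 171--176.
\bibitem{Be} A. Beilinson, Coherent sheaves on $\mathbb{P}^n$ and problems of linear algebra,
Funct. Anal. Appl. 12 (1978), 214--216.
\bibitem{BD} J. Bernstein (r\'edig\'e par P. Deligne), Le ``centre'' de Bernstein, in
Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984, 1--32.
\bibitem{Bez} R. Bezrukavnikov, Homological properties of representations of $p$-adic groups
related to geometry of the group at infinity, arXiv:math/0406223.
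\bibitem{BK} R. Bezrukavnikov, D. Kazhdan, Character values and Hochschild homology,
arXiv:1803.09442.
\bibitem{Bo} A. Bondal, Derived categories of toric varieties, Oberwolfach Reports 3 (2006),
284--286.
\bibitem{BoK} A. Bondal, M. Kapranov, Representable functors, Serre functors, and mutations,
Math. USSR Izv. 35 (1990), 519--541.
\bibitem{BP} J. Brodzki, R.~J. Plymen, Geometry of the smooth dual of $GL(n)$,
arXiv:math/0007107.
\bibitem{BuK} C.~J. Bushnell, P.~C. Kutzko, Semisimple types in $GL_n$, Compositio Math. 119
(1999), 53--97.
\bibitem{CHS} J.-L. Colliot-Th\'el\`ene, D. Harari, A.~N. Skorobogatov, Compactification
\'equivariante d'un tore (d'apr\`es Brylinski et K\"unnemann), Expo. Math. 23 (2005), 161--170.
\bibitem{FLTZ1} B. Fang, C.-C.~M. Liu, D. Treumann, E. Zaslow, A categorification of Morelli's
theorem, Invent. Math. 186 (2011), 79--114.
\bibitem{FLTZ2} B. Fang, C.-C.~M. Liu, D. Treumann, E. Zaslow, The coherent-constructible
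correspondence for toric Deligne--Mumford stacks, Int. Math. Res. Not. (2014), 914--954.
\bibitem{HN} N. Higson, V. Nistor, Cyclic homology of totally disconnected groups acting on
buildings, J. Funct. Anal. 141 (1996), 466--495.
\bibitem{HL} R.~B. Howlett, G.~I. Lehrer, On Harish-Chandra induction and restriction for
modules of Levi subgroups, J. Algebra 165 (1994), 172--183.
\bibitem{KP} T. Kaletha, G. Prasad, Bruhat--Tits theory: a new approach, Cambridge University
Press, 2023.
\bibitem{Ku} T. Kuwagaki, The nonequivariant coherent-constructible correspondence for toric
stacks, Duke Math. J. 169 (2020), 2125--2197; arXiv:1610.03214.
\bibitem{La} V. Lafforgue, $K$-th\'eorie bivariante pour les alg\`ebres de Banach et conjecture
de Baum--Connes, Invent. Math. 149 (2002), 1--95.
\bibitem{Mo} L. Morris, Level zero $G$-types, Compositio Math. 118 (1999), 135--157.
\bibitem{MP} A. Moy, G. Prasad, Jacquet functors and unrefined minimal $K$-types, Comment.
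Math. Helv. 71 (1996), 98--121.
\bibitem{Ne} A. Neeman, The connection between the $K$-theory localization theorem of Thomason,
Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel, Ann. Sci. \'Ecole
Norm. Sup. 25 (1992), 547--566.
\bibitem{SS} P. Schneider, U. Stuhler, Representation theory and sheaves on the Bruhat--Tits
building, Publ. Math. IH\'ES 85 (1997), 97--191.
\bibitem{Va} D. Vaintrob, Mirror symmetry and the $K$ theory of a $p$-adic group, Ph.D. thesis,
MIT, 2016.
\end{thebibliography}
\end{document}
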